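# Simplicial arrangements of large rank are classical

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every irreducible simplicial hyperplane arrangement of rank $n\ge 7000$ is linearly isomorphic to the braid arrangement or to one of the $n+1$ arrangements between $D_n$ and $B_n$. No integrality, symmetry or supersolvability is assumed, and the proof uses no computer. We also prove that all these arrangements have real-rooted primitive Eulerian polynomials. This settles the conjecture of Bastidas, Hohlweg and Saliola for reflection arrangements, and their conjecture for simplicial arrangements in the irreducible case of large rank.

## 1. Introduction

All arrangements are finite, real, central and essential. An arrangement is *simplicial* if all its chambers are simplicial cones, and *irreducible* if it is not a product. The basic examples are given by the linear forms

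$$A_n:\ x_i-x_j\ \ (0\le i<j\le n),\qquad D_{n,k}:\ x_i\pm x_j\ \ (1\le i<j\le n),\ \ x_1,\dots,x_k,$$

where $0\le k\le n$. Thus $D_{n,0}=D_n$ and $D_{n,n}=B_n$. Call an irreducible arrangement *classical* if it is linearly isomorphic to some $A_n$ or $D_{n,k}$.

### Previous results

The classification of simplicial arrangements is an open problem going back to Melchior [Me].

- In rank three there is Grünbaum's catalogue [Gr]. Cuntz [Cu] completed it up to 27 lines, and new examples are still being found [Si].
- In rank four, finiteness of the number of irreducible examples is only conjectured [Ge].
- In arbitrary rank, classifications are known under strong extra hypotheses. Cuntz and Heckenberger [CH] classified the crystallographic arrangements, and Cuntz and Mücksch [CM] the supersolvable simplicial ones.

To my knowledge, there was no rank $n\ge3$ in which the irreducible simplicial arrangements had been classified or shown to be finite in number.

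Bastidas, Hohlweg and Saliola [BHS] introduced the *primitive Eulerian polynomial*

$$P_{\mathcal A}(z)=\sum_X|\mu(\{0\},X)|\,(z-1)^{\operatorname{codim}X},$$

where $X$ runs over the flats, ordered by inclusion. They conjectured that it is real-rooted for every real reflection arrangement, and more generally for every simplicial arrangement. They proved this in rank at most three, and in types A and B using results of Frobenius and Savage–Visontai. By computer they checked the exceptional types, $D_n$ for $n\le300$, and $D_{n,k}$ for $n\le150$.

### New results

**Theorem A.** *Every irreducible simplicial arrangement of rank $n\ge7000$ is classical. Thus there are exactly $n+2$ of them up to linear isomorphism.*

One ingredient holds without the large-rank assumption.

**Theorem B.** *An irreducible simplicial arrangement that has a classical restriction of rank at least $4$ is classical.*

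**Theorem C.** *The polynomial $P_{D_{n,k}}$ is real-rooted for all $n\ge2$ and $0\le k\le n$. Consequently $P_{\mathcal A}$ is real-rooted for every real reflection arrangement, and for every simplicial arrangement with no irreducible factor of rank between $4$ and $6999$.*

For Theorem C we prove the cases $n>150$, and cite the computations of [BHS] for $n\le150$ and the exceptional types.

Since $D_{n,k}$ is a restriction of $D_{n+k}$, Theorem A has further consequences for irreducible arrangements of rank at least $7000$.

1. Every simplicial arrangement is a restriction of a Weyl arrangement. Hence its $h$-polynomial is $\gamma$-positive [DHMPR], as Gal's conjecture predicts.
2. Manecke and Sanyal [MS] proved that strongly inscribable arrangements are simplicial, and conjectured that they are restrictions of reflection arrangements. Their conjecture holds in these ranks.
3. The arrangement of a Euclidean $\vee$-system is simplicial [BPV], and is therefore classical.

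I have not optimized the number $7000$. The arrangement $E_8$ shows that the true threshold is at least $9$. In ranks $4$ to $6999$, the classification and the general conjecture of [BHS] remain open.

### Outline

Section 3 proves Theorem B. Section 4 gives a criterion for a rank-four arrangement to be classical. In Section 5 we average Euler's formula over all rank-three restrictions. Together with a pigeonhole argument, this produces one chamber at which every small irreducible localization is classical. Section 6 shows that such a chamber forces the whole arrangement to be classical. Section 7 proves Theorem C.

## 2. Preliminaries

A *root* is a nonzero linear form whose kernel belongs to the arrangement. We identify an arrangement with its set $\Phi$ of roots, and we list and count roots up to scalars.

Let $W$ be a subspace spanned by roots. The associated *localization* is $\Phi\cap W$. The associated *restriction* consists of the nonzero images of roots modulo $W$. Both operations preserve simpliciality [CM, §2]. In Sections 2–6 all arrangements are simplicial.

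Fix a chamber, with inward normals $\alpha_i$, $i\in I$, called its *simple roots*. Every root $\sum c_i\alpha_i$ has all $c_i\ge0$ or all $c_i\le0$. For $T\subseteq K\subseteq I$, write

- $\Phi_K$ for the localization consisting of the roots supported in $K$;
- $\Phi_K^T$ for the restriction of $\Phi_K$ obtained by deleting the coordinates outside $T$;
- $\Phi^T$ for $\Phi_I^T$.

The $\alpha_t$ with $t\in T$ are simple roots of $\Phi^T_K$.

Following [CM], the *graph* of the chamber has node set $I$, with $i\sim j$ when $|\Phi_{ij}|\ge3$. *Crossing $i$* leads to the adjacent chamber with simple roots $-\alpha_i$ and $\alpha_j+a_j\alpha_i$ for $j\ne i$. Here $a_j\ge0$, and $a_j>0$ exactly when $j\sim i$. We keep the names of the nodes when crossing. The chambers reached by crossing nodes of $K$ form the *$K$-residue*. They correspond bijectively to the chambers of $\Phi_K$.

Parts (a)–(c) of the next lemma are essentially in [CM, §3].

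**Lemma 2.1.**

(a) *Crossing $i$ does not change whether $j\sim k$, unless $j$ and $k$ are both neighbours of $i$.*

(b) *Every root has connected support, and $\Phi$ is irreducible if and only if the graph is connected.*

(c) *Two nodes are adjacent in $\Phi_K^T$ if and only if they are joined by a path with interior in $K\setminus T$. In particular, restrictions of irreducible arrangements are irreducible.*

(d) *Suppose that $j$ is the only neighbour of $i$ and that $\Phi_{ij}=\{\alpha_i,\alpha_j,\alpha_i+\alpha_j\}$. Then $c_i\le c_j$ for every positive root other than $\alpha_i$.*

*Proof.* (a) This is clear if $i\in\{j,k\}$. Otherwise, say $k\not\sim i$. If also $k\not\sim j$, then $\alpha_i,\alpha_j,\pm\alpha_k$ are both simple systems of $\Phi_{ijk}$. Hence $\Phi_{ijk}=\Phi_{ij}\cup\{\alpha_k\}$, and $k\not\sim j$ after crossing $i$. Crossing back gives the converse.

(b) Let $K=K_1\sqcup K_2$ with no edges between the parts. By (a) this persists throughout the $K$-residue, so the spans of the two groups of simple roots never change. Every root of $\Phi_K$ is simple for some chamber, so $\Phi_K=\Phi_{K_1}\cup\Phi_{K_2}$. Conversely, a product has a disconnected graph.

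(c) Necessity follows from (b). For sufficiency, delete one coordinate at a time. It is enough to show that if $s\sim i\sim t$ and $s\not\sim t$, then some root has support $\{s,i,t\}$. After crossing $s$, the roots $\alpha_i+a\alpha_s$ (with $a>0$) and $\alpha_t$ are adjacent by (a). So some positive combination of them is a root.

(d) The root stays positive after crossing $i$, and its coefficient on $-\alpha_i$ is then $c_j-c_i$. ∎

**Lemma 2.2.** *Let $v$ span a one-dimensional flat. Put $S=\{\beta\in\Phi:\beta(v)=1\}$ and $Q=\operatorname{conv}S$.*

(a) *The vertices of $Q$ are the elements of $S$ that are simple for a chamber containing $v$ in its closure. Every edge of $Q$ is parallel to a root.*

(b) *Suppose that every root involves at most two of the coordinates $x_l$, and that $v$ is the $i$-th coordinate vector. Let $x_i-ax_j$ and $x_i-bx_k$ be roots, with $i,j,k$ distinct and $ab\ne0$. If neither remains a root when $a$, respectively $b$, is multiplied by a factor greater than $1$, then $ax_j-bx_k$ is a root.*

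*Proof.* (a) Let $\alpha\in S$ be simple for such a chamber. Then $S-\alpha$ lies in the cone generated by the other simple roots. So the normal fan of $Q$ coarsens the fan of the localization at $v$, and both assertions follow.

(b) Write points of $S$ as $x_i-\sum s_lx_l$. The function $s_j/a+s_k/b$ is maximal exactly at the two given points, so they span an edge. ∎

Let $\eta$ be a root and $\bar\Phi$ the restriction to $\ker\eta$. Call a root of $\bar\Phi$ *multiple* if it is the image of two non-proportional roots of $\Phi$.

**Lemma 2.3.** *The plane spanned by two non-proportional multiple roots contains a third root of $\bar\Phi$.*

*Proof.* Otherwise the corresponding rank-three localization, viewed in the affine plane $\eta=1$, consists of two families of at least two parallel lines each. It has a parallelogram as a chamber. ∎

**Lemma 2.4.** *Let $n\ge3$. Suppose that $\Phi$ contains $x_1-x_2$ and all $x_i\pm x_j$ with $1\le i<j\le n$, $(i,j)\ne(1,2)$. Suppose that every other root is a coordinate or lies in $\langle x_1,x_2\rangle$. Then $\Phi\subseteq B_n$. If $n\ge4$, then $\Phi\cong D_{n,k}$ for some $k$.*

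*Proof.* Suppose that $x_1-ax_2$ is a root with $a\ne0,\pm1$. By symmetry we may take $|a|>1$ and maximal. Lemma 2.2(b) then makes $ax_2-x_3$ a root, which is excluded. So $\Phi\subseteq B_n$.

Let $n\ge4$, and suppose that $x_1+x_2$ is not a root. Then

$$x_1-x_3,\quad x_1-x_4,\quad x_2+x_3,\quad x_2+x_4,\quad x_3-x_4$$

form a localization. It violates Lemma 2.3 for $\eta=x_3-x_4$. ∎

We also use the standard fact that restrictions and irreducible localizations of classical arrangements are classical.

## 3. Proof of Theorem B

By Lemma 2.1(c) and induction, we may assume that the restriction $\bar\Phi$ to a hyperplane $\ker\eta$ is $A_n$ or $D_{n,k}$, with $n\ge4$. Extend the linear forms on $\ker\eta$ to the whole space by a linear splitting. For $\beta\in\bar\Phi$ put

$$\Lambda(\beta)=\{t:\beta-t\eta\in\Phi\},\qquad M(\beta)=\max\Lambda(\beta).$$

Then $M(\beta)+M(-\beta)\ge0$, with strict inequality exactly when $\beta$ is multiple.

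If $\beta,\gamma$ are simple roots of the rank-two localization they span, and $a\beta+b\gamma$ is a root with $a,b\ge0$, then

$$M(a\beta+b\gamma)\le aM(\beta)+bM(\gamma).\tag{3.1}$$

Indeed, the corresponding rank-three localization of $\Phi$ has a chamber with simple roots $\eta,\ \beta-t\eta,\ \gamma-t'\eta$. Every lift of $a\beta+b\gamma$ is a positive root for this chamber, which gives $M(a\beta+b\gamma)\le at+bt'$.

If $\beta,\gamma,\beta+\gamma$ form a localization $A_2$ and are not multiple, then (3.1) and its negative give $M(\beta+\gamma)=M(\beta)+M(\gamma)$. So $M$ is linear on any root system $\{x_i-x_j\}$ or $\{\pm x_i\pm x_j\}$ in at least three coordinates that has no multiple roots. By changing the splitting we can make $\Lambda=\{0\}$ on it.

### Type A

We prove the following for $\bar\Phi=A_n$ with $n\ge3$, without assuming irreducibility.

(∗) *Either no root is multiple and $\Phi$ is reducible, or $\Phi\cong A_{n+1}$. In the second case there is an index $p$, the centre, such that the multiple roots are the $x_p-x_i$, and each has exactly two lifts.*

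By (3.1), the relation "$x_i-x_j$ is not multiple" is an equivalence relation on the indices. By Lemma 2.3, there are no two disjoint pairs of inequivalent indices. There are at least four indices, so one class contains all but at most one of them.

If there is only one class, we can make $\Lambda=\{0\}$ everywhere, and $\Phi$ is reducible. Otherwise let $0$ be the exceptional index, and make $\Lambda(x_i-x_j)=\{0\}$ for $i,j\ge1$. By (3.1), the maximum and minimum of $\Lambda(x_i-x_0)$ do not depend on $i$. We normalize them to be $1$ and $0$.

Put $x_0=0$ and consider the localization at $\langle\eta,x_i,x_j\rangle$ in the plane $\eta=1$. It consists of a rectangular grid on the unit square and the single diagonal $x_i=x_j$. This diagonal must cut every rectangle of the grid into two triangles, so there is only one rectangle. Hence $\Lambda(x_i-x_0)=\{0,1\}$, which proves (∗).

### Type $D_{n,k}$

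Call the roots $\pm x_i\pm x_j$ *long*. For each sign vector $\varepsilon$, the roots $\varepsilon_ix_i-\varepsilon_jx_j$ form a localization $A_{n-1}$ of $\bar\Phi$, to which (∗) applies.

*Suppose that some long root is multiple.* Then some $\varepsilon$ has a centre, say $1$. Changing one sign $\varepsilon_j$ with $j\ne1$ preserves at least two multiple roots involving $x_1$, so the centre is still $1$. Hence the multiple long roots are exactly the $x_1\pm x_j$.

As above, we can normalize so that $\Lambda(x_i\pm x_j)=\{0\}$ and $\Lambda(x_1\pm x_j)=\{0,1\}$ for $i,j\ge2$. Suppose $x_j\in\bar\Phi$ with $j\ge2$, and choose $l\ne1,j$. Lemma 2.3, applied with $x_1-x_l$, shows that $x_j$ is not multiple. Applying (3.1) to $x_l\pm x_j=(x_l\mp x_j)\pm2x_j$ gives $M(\pm x_j)\ge0$. Thus $\Lambda(x_j)=\{0\}$.

In the coordinates $x_1-\eta,x_1,x_2,\dots,x_n$, Lemma 2.4 now shows that $\Phi$ is classical.

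*Suppose that no long root is multiple.* Make $\Lambda=\{0\}$ on the long roots and put $x_0=\eta$. Every remaining root other than $x_0$ has the form $x_j-tx_0$. By irreducibility some $t$ is nonzero. Rescale $x_0$ so that the largest $|t|$ is $1$, attained for $j=1$, say. Lemma 2.2(b) shows that $x_l\pm x_0$ are roots for all $l\ge2$. Repeating the argument with $j=2$ gives this for $l=1$ too.

Suppose that some $x_j-tx_0$ is a root with $0<|t|<1$. We may assume that $j=1$ and that $t$ is the largest such value in $(0,1)$. Consider the localization at $\langle x_0,x_1,x_2\rangle$ in the plane $x_0=1$. For small $\delta>0$, the segment $t<x_1<1$, $x_2=\delta$ lies in a bounded chamber with two parallel edges. This is impossible. So every $t$ is $0$ or $\pm1$, and $\Phi$ is classical. ∎

## 4. Tight nodes

### The polygon at a vertex

Let $\Psi$ be irreducible of rank three, with nodes $1,2,3$ and $m=|\Psi_{12}|\ge3$. Define $v$ by $\alpha_1(v)=\alpha_2(v)=0$ and $\alpha_3(v)=1$. Take $S$ and $Q$ as in Lemma 2.2.

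List the positive roots of $\Psi_{12}$ in angular order as $\beta_1=\alpha_2,\dots,\beta_m=\alpha_1$, and put $\beta_{r+m}=-\beta_r$. The $2m$ chambers at $v$ have simple roots

$$-\beta_r,\quad\beta_{r+1},\quad p_r\qquad(r\in\mathbb Z/2m),$$

where the $p_r$ run through the vertices of $Q$ and $p_0=\alpha_3$. We have $p_r-p_{r-1}=e_r\beta_r$ with $e_r\ge0$. Since all the graphs are connected, $e_r+e_{r+1}>0$. So each vertex equals $p_r$ for either one or two values of $r$, and we call it *single* or *double* accordingly. In particular, $Q$ has at least $m$ vertices.

Suppose that a hyperplane $H\ni v$ of $\Psi$ has a restriction with $m'$ roots. Then $S$ lies on $m'-1$ parallel lines, so $m\le2(m'-1)$. The same bound holds for the multiplicity of each of the $m'$ one-dimensional flats in $H$, trivially so when the multiplicity is $2$. Thus

$$|\Psi|\ge2m,\qquad\text{and}\qquad|\Psi|\le1+m'(2m'-3)\ \text{ for every hyperplane }H\text{ of }\Psi.\tag{4.1}$$

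Let $q=p_{r-1}=p_r$ be a double vertex, and let $p^-,p^+$ be the points of $S$ nearest to $q$ on its two edges. Then

$$p^+-p^-\ \text{ is parallel to }\ \beta_r.\tag{4.2}$$

To see this, cross the wall $q$ from the two chambers in question. The new simple systems are $(p^-,\beta_r,-q)$ and $(-\beta_r,p^+,-q)$. Since $\langle q,\beta_r\rangle$ contains only two roots, these chambers are adjacent across $\beta_r$. So $p^+$ and $p^-$ are proportional modulo $\beta_r$, and evaluating at $v$ gives (4.2).

### Tightness

Call a node $t$ *tight* in $\Phi$ if $\Phi^{I\setminus t}=\Phi_{I\setminus t}$. This means that deleting the $\alpha_t$-term of any root gives a root or zero.

**Lemma 4.1.** *In the situation above, suppose that $1\sim2\sim3$ and that $3$ is tight. List the vertices of $Q$ cyclically as $q_0=p_0,\ q_1=p_1,\ q_2,\dots,q_{l-1}$.*

(i) *For $1\le r<l$, the vector $q_r-q_0$ is a positive multiple of $\beta_r$. The set $S$ lies in the union of the segments $[q_0,q_r]$.*

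(ii) *If $1\not\sim3$, then $l=m$ and every vertex is double. If $1\sim3$, then $l=m+1$, and the single vertices are $q_0$ and one other.*

(iii) *We have $e_2=0$. Equivalently, $1\not\sim3$ after crossing $2$.*

(iv) *The only points of $S$ on the boundary of $Q$ are the vertices.*

*In particular, if $1\not\sim3$ and $m=3$, then $\Psi\cong A_3$. Its roots are the three vertices and their differences.*

*Proof.* By tightness, every point of $S$ lies on a ray $q_0+\mathbb R_{\ge0}\beta_r$ with $1\le r\le m$. The vertices other than $q_0$ lie on different rays, so $m\le l\le m+1$. If $1\not\sim3$, then the ray with $r=m$ contains no point of $S$ except $q_0$, so $l=m$. If $1\sim3$, then $q_0$ is single, so $l=m+1$. Counting the $2m$ chambers gives (i) and (ii).

If $e_2>0$, then $q_2-q_0=e_1\beta_1+e_2\beta_2$ is not parallel to $\beta_2$. This proves (iii).

For edges not containing $q_0$, (iv) follows from (i). Now apply (4.2) at $q_1$. We have $p^+=q_2$, and $q_2-q_0$ is parallel to $\beta_2$, so $p^-=q_0$. The other edge at $q_0$ is symmetric: exchange $1$ and $2$ if $1\sim3$, and otherwise first cross $1$. ∎

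**Proposition 4.2.** *Let $\Theta$ have rank four, with $1\sim2$, $3\sim4$, and $\{1,2,3\}$ connected. Suppose that $3$ is tight in $\Psi=\Theta_{123}$ and that $4$ is tight in $\Theta$. Then $\Theta$ is classical.*

*Proof.* We may assume $2\sim3$, and we use the notation of Lemma 4.1 for $\Psi$. Tightness of $\alpha_4$ passes to every rank-three localization whose simple roots are $\alpha_4$ and two roots of $\Psi$.

**Step 1: the only neighbour of $4$ is $3$.** Any other neighbour of $4$ is adjacent to $3$, by tightness and Lemma 2.1(c). So after renumbering we may suppose $4\sim2$.

Apply Lemma 4.1(i) to $\Theta_{124}$ and $\Theta_{324}$. It shows that all non-simple roots of $\Psi_{12}$ and $\Psi_{23}$ are multiple with respect to $\eta=\alpha_4$. In particular $\beta_2$ and $q_1$ are multiple. By Lemma 4.1(iii), their span contains no third root of $\Psi=\Theta^{123}$. This contradicts Lemma 2.3.

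**Step 2: roots over the vertices.** Throughout the $\{1,2\}$-residue, the fourth simple root is $\alpha_4$ and its only neighbour is $3$. For adjacent vertices $q,q'$ of $Q$, this residue contains a chamber with simple roots

$$(\gamma,\ q'-q,\ q,\ \alpha_4).\tag{4.3}$$

Call its nodes $a,b,3,4$. By Lemma 4.1(iv), $|\Theta_{b3}|=3$. So the last sentence of that lemma gives $\Theta_{b34}\cong A_3$. The roots of $\Theta_{b34}$ outside $\Psi$ are $\alpha_4$, $\alpha_4+tq$ and $\alpha_4+tq'$, for a single $t>0$. Going around $Q$ and rescaling $\alpha_4$, we obtain:

$$\text{for every vertex }q,\quad\alpha_4+tq\text{ is a root if and only if }t\in\{0,1\}.\tag{4.4}$$

**Step 3: $l\le4$.** Suppose $l\ge5$. At least one of $q_2,q_3$ is double. Write $(q^-,q,q',q'')$ for $(q_1,q_2,q_3,q_4)$ or its reverse, so that $q$ is double. Then the graph of (4.3) is the path $a,b,3,4$. Also $\gamma$ is parallel to $q'-q^-$, by (4.2) and Lemma 4.1(iv).

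Crossing $3$ and then $4$ gives the chambers

$$C'=(\gamma,\ q',\ -q,\ \alpha_4+q),\qquad C''=(\gamma,\ q',\ \alpha_4,\ -\alpha_4-q).$$

Both have the same path as graph, by Lemma 2.1(a) and because $\Theta_{b34}\cong A_3$.

Lemma 4.1(iii) applies to the first three nodes of $C''$. It shows that $a\not\sim3$ after crossing $b$ from $C''$. The crossings of the non-adjacent nodes $b$ and $4$ commute, and by Lemma 2.1(a) crossing $4$ does not affect the pair $a,3$. Hence $a\not\sim3$ also after crossing $b$ from $C'$.

In $\Psi$ this last chamber is $(\rho,-q',q'-q)$, where $\rho\in\langle\gamma,q'\rangle=\langle q^-,q'\rangle$. Since $a\not\sim3$, crossing its third wall gives $(\rho,-q,q-q')$.

We can also reach this chamber from the other side. Start from the chamber $(\gamma',q-q',q')$ at $v$ and cross $q'$, obtaining $(\gamma'',q,-q')$. If $q'$ is double, then $\gamma''=\gamma'$ is parallel to $q''-q$. If $q'$ is single, then $\gamma''=q''$. Crossing $q$ now gives $(\rho,-q,q-q')$, because these are the six chambers around a triple point. Hence $\rho\in\langle q,q''\rangle$.

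So $\rho$ is proportional to the intersection point of the diagonals $[q_1,q_3]$ and $[q_2,q_4]$, and that point belongs to $S$. But it lies in the interior of the triangle $q_0q_2q_3$. This contradicts Lemma 4.1(i).

**Step 4: identification.** By tightness and Lemma 2.1(b), every root of $\Theta$ outside $\Psi$ has the form $\alpha_4+t\sigma$ with $\sigma\in S$.

If $l=3$, then $\Psi\cong A_3$. By (4.4), the roots of $\Theta$ are the differences of $0,q_0,q_1,q_2,-\alpha_4$. So $\Theta\cong A_4$.

Let $l=4$. If $m=4$, then $e_r>0$ exactly for odd $r$. If $m=3$, then $e_2=e_{-1}=0$ by Lemma 4.1(iii) and symmetry. In both cases $Q$ is a parallelogram. Choose coordinates with

$$(q_0,q_1,q_2,q_3)=(x_3-x_2,\ x_3-x_1,\ x_3+x_2,\ x_3+x_1).$$

The roots of $\Psi_{12}$ are $x_2\pm x_1$ and $x_2$, together with $x_1$ when $m=4$, by (4.2). The points of $S$ other than the vertices lie on $[q_0,q_2]\subset\langle x_2,x_3\rangle$. By Lemma 2.4, the only possible such point is $x_3$.

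Put $x_4=x_3+\alpha_4$. By (4.4), the roots outside $\Psi$ are $x_4\pm x_1$, $x_4\pm x_2$, $x_4-x_3$, and possibly other elements of $\langle x_3,x_4\rangle$. Lemma 2.4 shows that $\Theta$ is classical. ∎

## 5. A locally classical chamber

For a chamber $C$ and a set $T=\{i,j,k\}$ of three nodes, put

$$m_{ij}^k=\bigl|\Phi^{ij}_{I\setminus k}\bigr|,\qquad\kappa(C,T)=\frac1{m_{ij}^k}+\frac1{m_{ik}^j}+\frac1{m_{jk}^i}-1.$$

The three denominators are the multiplicities at the corners of the corresponding triangle of $\Phi^T$. Call $T$ *good* if all three are at most $6$.

**Lemma 5.1.** *Let $\Phi$ be irreducible of rank at least $3$. Then some chamber $C$ satisfies $\sum_T\kappa(C,T)>0$. For this chamber, more than $1/8$ of the triples are good.*

*Proof.* A simplicial arrangement of rank three triangulates the sphere, say with $f_0$ vertices and $f_2$ triangles. A vertex of multiplicity $m$ lies in $2m$ triangles. So the sum of $\kappa$ over all triangles is $2f_0-f_2=4$. This is Melchior's relation [Me].

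Each pair $(C,T)$ determines a three-dimensional flat $X$ and a chamber of the restriction to $X$. Every chamber of that restriction arises from the same number of pairs, namely the number of chambers of the localization at $X$. Hence $\sum_{C,T}\kappa(C,T)>0$, which gives $C$.

By irreducibility, at most one of the three multiplicities is $2$. So $\kappa\le\frac16$ always, and $\kappa\le\frac12+\frac13+\frac17-1=-\frac1{42}$ if $T$ is not good. The proportion $p$ of good triples satisfies $p/6>(1-p)/42$, so $p>1/8$. ∎

**Proposition 5.2.** *Let $\Phi$ be irreducible of rank $n\ge7000$, and let $C$ be as in Lemma 5.1. Then $\Phi_J$ is classical for every connected set $J$ of at most $7$ nodes.*

*Proof.* Number the nodes $1,\dots,n$, starting with $J$, so that each node after the first is adjacent to an earlier one. Choosing such a parent for each gives a spanning tree. Let $d_i$ be the degree of $i$ in this tree.

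**Choosing a triple.** Put $j'=\max(j,7)$. There is a good triple $i<j<k$ with

$$k-j'-1>93\,(d_i+d_j-1).\tag{5.1}$$

Indeed, for each pair $i<j$, at most $6+93(d_i+d_j-1)$ values $k>j$ violate (5.1). The average of $d_i+d_j-1$ over all pairs is less than $3$. So fewer than $285\binom n2$ triples violate (5.1). On the other hand, there are more than $\frac{n-2}{24}\binom n2>291\binom n2$ good triples.

Removing $i$ and $j$ splits the tree into at most $d_i+d_j-1$ components. By (5.1), one component $U$ has at least $94$ nodes strictly between $j'$ and $k$. Let $u_1<\dots<u_{94}$ be the first $94$ of them, and put

$$K_s=\{1,\dots,j'\}\cup\{u_1,\dots,u_s\}\qquad(0\le s\le94).$$

Each $K_s$ is closed under taking parents. So $K_s$ is connected, and so is $K_s\cap U$ when it is nonempty. Also $J\subseteq K_s$ and $k\notin K_s$.

**Pigeonhole.** The $95$ numbers $|\Phi^{ij}_{K_s}|$ are nondecreasing and lie in $\{3,4,5,6\}$. Put $\nu_m=2m^2-5m+2$. Since

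$$\sum_{m=3}^6(\nu_m+1)=6+15+28+45=94,$$

some value $m$ is taken on an interval $s_0\le s\le s_1$ with $s_1-s_0>\nu_m$.

Put $t=u_{s_0+1}$, and $\Psi_s=\Phi^{ijt}_{K_s}$ for $s_0<s\le s_1$. These irreducible arrangements increase with $s$. The node $t$ is tight in each of them, because

$$\Phi^{ij}_{K_{s_0}}\subseteq(\Psi_s)_{ij}\subseteq(\Psi_s)^{ij}=\Phi^{ij}_{K_s},$$

and both ends have $m$ roots. By (4.1), $2m\le|\Psi_s|\le1+m(2m-3)$, which leaves $\nu_m$ possible sizes. So $\Psi_s=\Psi_{s+1}$ for some $s$ with $s_0<s<s_1$.

Put $u=u_{s+1}$ and $\Theta=\Phi^{ijtu}_{K_{s+1}}$. Then $\Theta_{ijt}=\Psi_s=\Psi_{s+1}=\Theta^{ijt}$, so $u$ is tight. In $\Theta$ we have $i\sim j$. We also have $t\sim u$, by Lemma 2.1(c), since they are joined inside $K_{s+1}\cap U$.

By Proposition 4.2, $\Theta$ is classical. By Theorem B, so is $\Phi_{K_{s+1}}$. Hence so is its irreducible localization $\Phi_J$. ∎

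## 6. From local to global

We first recall the chambers of classical arrangements. In $A_r$ the graph is a path, and it is unchanged by crossings.

A chamber of $D_{r,k}$, $r\ge4$, is described by a signed permutation $y_1,\dots,y_r$ of the coordinates. Its simple roots are $y_i-y_{i-1}$ for $2\le i\le r$, together with $y_1$ if this is a root, and $y_1+y_2$ otherwise. Under crossings, each node $i\ge3$ keeps the form $y_i-y_{i-1}$.

- In the first case the graph is a path. Its first three nodes do not give $A_3$, while omitting the first node gives type A.
- In the second case the graph is a path with two *prongs* attached to one end. The prongs may be adjacent to each other.

Write $[a,b]=\{a,\dots,b\}$.

**Lemma 6.1.** *Suppose that the graph is the path $1,\dots,n$, with $n\ge4$. If $\Phi_{[1,n-1]}$ and $\Phi_{[2,n]}$ have type A, then $\Phi\cong A_n$.*

*Proof.* Write $\alpha_i=x_i-x_{i-1}$, scaled so that the two given localizations consist of differences $x_i-x_j$. The chambers of the $[2,n-1]$-residue are obtained by permuting $x_1,\dots,x_{n-1}$. They all have the same graph, because $1$ and $n$ have no common neighbour.

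Consider a root $\sum\lambda_ix_i$ with $\sum\lambda_i=0$, $\lambda_n>0$ and $\lambda_0\ne0$. It is positive for all these chambers. Lemma 2.1(d) at the node $n$ gives $\lambda_a\ge0$ for every $1\le a<n$. At the node $1$ it gives $\lambda_a\le0$. So the root is $x_n-x_0$. Such a root exists by Lemma 2.1(c). ∎

**Proposition 6.2.** *Let $\Phi$ be irreducible of rank at least $8$. Suppose that, at some chamber, $\Phi_J$ is classical for every proper connected set $J$. Then $\Phi$ is classical.*

*Proof.* **Reduction to a path or a cycle.** Every connected induced subgraph with at most six nodes is the graph of a classical arrangement. It follows that all degrees are at most $3$. It also follows that each node $u$ of degree $3$ has two prongs, that is, two neighbours adjacent only to $u$ and possibly each other.

Deleting all prongs leaves a connected graph of maximum degree at most $2$ in which each such $u$ is an endpoint. So there are at most two such $u$. Let $T$ omit one prong at each of them. By Lemma 2.1(c), the graph of $\Phi^T$ is a path or a cycle with at least six nodes.

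The arrangement $\Phi^T$ inherits the hypothesis. Indeed, for proper connected $J\subset T$, the arrangement $(\Phi^T)_J$ is a restriction of $\Phi_K$, where $K$ is the component of $J\cup(I\setminus T)$ containing $J$. By Theorem B we may replace $\Phi$ by $\Phi^T$.

So let the graph be a path or a cycle on $1,\dots,n$, with $n\ge6$. By the description of classical chambers, the middle three of any five consecutive nodes give $A_3$.

**The cycle.** Here every proper subpath has type A. This situation persists after crossing a node $i$. The localizations $\Phi_{I\setminus j}$ with $j\ne i$ are unchanged, so the graph is the same cycle. The new $\Phi_{I\setminus i}$ then has type A by Lemma 6.1.

Hence the graph of every chamber is a cycle. By Lemma 2.1(c), all $m_{ij}^k$ are at least $3$, so $\kappa\le0$ everywhere. This contradicts Lemma 5.1.

Now let the graph be a path. Call an end *special* if the three nodes at that end do not give $A_3$.

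**No special end.** Then $\Phi\cong A_n$ by Lemma 6.1.

**One special end.** We can write $\alpha_1=x_1$ and $\alpha_i=x_i-x_{i-1}$ for $i\ge2$. Here $\Phi_{[1,n-1]}$ consists of all $x_i\pm x_j$ with $i<j<n$ and some coordinates, and $\Phi_{[2,n]}$ consists of the differences of $x_1,\dots,x_n$.

Describe a chamber of the $[1,n-1]$-residue by signed coordinates $y_1,\dots,y_{n-1}$ as above. We claim that for every such chamber:

- the $n$-th simple root is $x_n-y_{n-1}$, and its only neighbour is $n-1$;
- $\Phi_{[n-2,n]}$ consists of the differences of $y_{n-3},y_{n-2},y_{n-1},x_n$.

This holds for the initial chamber. Whenever it holds, Lemma 6.1 shows that $\Phi_{[n-3,n]}$ consists of the differences of $y_{n-4},\dots,y_{n-1},x_n$. With Lemma 2.1(a), it follows that the claim survives crossing $n-3$, $n-2$ or $n-1$. Crossing any earlier node changes neither the last three simple roots nor the neighbours of $n$. This proves the claim.

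Every $\pm x_a$ with $a<n$ occurs as $y_{n-1}$, so all $x_n\pm x_a$ are roots. For any other root $\sum\lambda_ix_i$ with $\lambda_n>0$, Lemma 2.1(d) gives $\lambda_n\le\lambda_n\pm\lambda_a$ for all $a<n$ and both signs. So that root is $x_n$, and $\Phi$ is classical.

**Two special ends.** We can write the simple roots as

$$x_1,\quad x_2-x_1,\quad\dots,\quad x_{n-1}-x_{n-2},\quad h-x_{n-1}.$$

Here $\Phi_{[1,n-1]}$ lies between $D_{n-1}$ and $B_{n-1}$ in the coordinates $x_i$. The same holds for $\Phi_{[2,n]}$ in the coordinates $h-x_i$.

For each permutation $\sigma$, the cone $0<x_{\sigma(1)}<\dots<x_{\sigma(n-1)}<h$ lies in a chamber of the $[2,n-1]$-residue. This is because every simple root of that chamber belongs to one of the two known localizations and is positive on the cone. So the only hyperplanes meeting the open cone $\{0<x_i<h\text{ for all }i\}$ are the $x_i=x_j$.

The four roots

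$$x_1+x_2,\quad2h-x_1-x_2,\quad x_3+x_4,\quad2h-x_3-x_4$$

span a rank-three localization containing no $x_i-x_j$. The open cone projects onto the region where these four roots are positive. That region is therefore a chamber with four walls, a contradiction. ∎

**Proof of Theorem A.** Take the chamber given by Proposition 5.2. By induction on $|J|$, using Proposition 6.2 for $|J|\ge8$, the arrangement $\Phi_J$ is classical for every connected $J$. This includes $J=I$. The $n+2$ classical arrangements have different numbers of hyperplanes, so they are pairwise non-isomorphic. ∎

## 7. Proof of Theorem C

The polynomial $P_{\mathcal A}$ is multiplicative over products. By Theorem A and the results of [BHS] recalled in Section 1, it remains to treat $D_{m+1,k}$ for $m\ge150$. We use Hurwitz stability, as Yang and Zhang [YZ] did for the ordinary Eulerian polynomials of type D.

Put $b_m=P_{B_m}$. It is proved in [BHS, §§6, 8] that $b_0=1$,

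$$b_{m+1}=(2m+1)z\,b_m+2z(1-z)b_m',\qquad P_{D_{m+1,k}}=b_{m+1}(z)-t\,z^{m+1}b_m(1/z),$$

where $t=m+1-k$. Define $N_m(w)=b_m(w^2)+w^{2m+1}b_m(w^{-2})$. Then $P_{D_{m+1,k}}(w^2)$ is the even part of $N_{m+1}-twN_m$. Both summands of $N_m$ satisfy the same recurrence, so

$$N_0=1+w,\qquad N_{m+1}=(2m+1)w^2N_m+w(1-w^2)N_m'.\tag{7.1}$$

For $m\ge1$ we can write $N_m=w\prod_{l=1}^{2m-1}(w+a_l)$. Then

$$r(w):=\frac{N_{m+1}}{wN_m}=w+\frac1w+\sum_l\frac{1+a_lw}{w+a_l},$$

and

$$\operatorname{Re}\frac{1+aw}{w+a}=\frac{(1+|a|^2)\operatorname{Re}w+(1+|w|^2)\operatorname{Re}a}{|w+a|^2}.\tag{7.2}$$

Starting from $N_1=w(w+1)$, induction shows that all $\operatorname{Re}a_l>0$.

**Proposition 7.1.** *For $m\ge150$ and real $y\ne0$, we have $\operatorname{Re}r(iy)\ge m+1$.*

This implies Theorem C. Apply the minimum principle to the real part of $r-w-1/w$, which is bounded on the right half-plane. It gives $\operatorname{Re}r>m+1\ge t$ for $\operatorname{Re}w>0$. So the real polynomial $p=N_{m+1}-twN_m$ has no zeros there. Since also $p(-1)=0$, we get $|p(w)|>|p(-w)|$ for $\operatorname{Re}w>0$. Thus the even part of $p$ has only purely imaginary zeros, and $P_{D_{m+1,k}}$ is real-rooted.

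To prove the proposition, put $F_m=N_m/(1-w^2)^{m+1/2}$ for $|w|<1$. By (7.1),

$$F_m=\Bigl(w\frac d{dw}\Bigr)^m\frac{1+w}{\sqrt{1-w^2}}.$$

**Lemma 7.2.** *Let $m\ge150$. Suppose that $\operatorname{Re}\tau>0$, $\operatorname{Im}\tau\in\{0,-\pi/2\}$ and $1\le|\tau|^2\le3.3\sqrt m$. Put $G=\sqrt{2/\pi}\,\Gamma(m+\frac12)\,\tau^{-m-1/2}$. Then*

$$|F_m(e^{-\tau})/G-1|\le|\tau|/m.$$

*If $\tau$ is real, then also $|F_m(-e^{-\tau})/G|\le\tau/m$.*

*Proof.* Let $g(x)=\Gamma(x+\frac12)/(\sqrt x\,\Gamma(x))$. The coefficient of $w^{2x}$ in $F_0$ is $g(x)/\sqrt{\pi x}$ for positive integers $x$, and $g(x)^{-1}/\sqrt{\pi x}$ for $x\in\{\frac12,\frac32,\dots\}$.

Put $h_k=\frac12(g+(-1)^kg^{-1})$ and $\tau_k=\tau+\pi ik$. Poisson summation, followed by rotation of each contour to $x=u/(2\tau_k)$ with $u>0$, gives

$$\frac{F_m(e^{-\tau})}G=\sum_{k\in\mathbb Z}\Bigl(\frac\tau{\tau_k}\Bigr)^{m+1/2}E_k,\qquad E_k=\int_0^\infty\frac{u^{m-1/2}e^{-u}}{\Gamma(m+\frac12)}\,h_k\Bigl(\frac u{2\tau_k}\Bigr)du.\tag{7.3}$$

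For $F_m(-e^{-\tau})$ the same formula holds with $h_{k+1}$ in place of $h_k$.

We bound $h_k$ on $\operatorname{Re}x>0$. We have the classical formula

$$\log g(x)=-\int_0^\infty e^{-xu}\,\frac{\tanh(u/4)}{2u}\,du.$$

The function $\tanh(u/4)/(2u)$ decreases from $1/8$ to $0$. So integration by parts gives $|\log g(x)|\le1/(4|x|)$, which we use for $|x|\ge\frac14$. For $|x|\le\frac14$ we use the beta-integral bounds

$$|g(x)|\le\sqrt{\pi|x|},\qquad|g(x)|^{-1}\le\frac{2|x+\frac12|}{\sqrt{\pi|x|}}.$$

In both ranges we obtain $|h_k-1|\le0.15/|x|^2$ for even $k$, and $|h_k|\le1/(3|x|)$ for odd $k$. Hence

$$|E_k-1|\le0.61\,|\tau_k|^2/m^2\quad(k\text{ even}),\qquad|E_k|\le0.67\,|\tau_k|/m\quad(k\text{ odd}).$$

In particular $|E_k|\le2|\tau_k/\tau|^2$ for all $k$.

The indices with $|\tau_k|>|\tau|$ come in pairs satisfying $|\tau_k|^2\ge|\tau|^2+\pi^2j^2$, for $j=1,2,\dots$. Put $\xi=2.9/\sqrt m$ and $d=(m-\frac32)/2$. These terms contribute to (7.3) at most

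$$4\sum_{j\ge1}(1+j^2\xi)^{-d}\le\frac{2\pi^2}{3\xi}(1+\xi)^{1-d}\le2.3\sqrt m\,e^{-1.2\sqrt m}<\frac{0.01}m.$$

The remaining terms are $k=0$ and, when $\tau$ is not real, $k=1$. Since $1\le|\tau|\le0.043\,m$, the total error is at most $(0.03+0.67+0.01)|\tau|/m$. The same estimates with the parities exchanged give the last assertion. ∎

*Proof of Proposition 7.1.* The function $r$ has real coefficients and satisfies $r(1/w)=r(w)$. So by continuity it suffices to treat $0<y<1$. Put $y_0=1/(3m+3)$. For $m\ge150$ we have

$$\log^2(3m+3)+\pi^2/4\le3.3\sqrt m\le0.27\,m.$$

*The range $y_0\le y<1$.* Write $y=e^{-s}$ and $\tau=s-i\pi/2$. We have $r=(w^{-1}-w)F_{m+1}/F_m$. Lemma 7.2 for $m$ and $m+1$ gives

$$r(iy)=(2m+1)\cosh s\;\frac{1+\epsilon}{\pi/2+is},\qquad|\epsilon|\le2.1\,|\tau|/m.$$

Therefore

$$\operatorname{Re}r(iy)\ge(2m+1)\,\frac{\cosh s}{|\tau|^2}\Bigl(\frac\pi2-\frac{2.1\,|\tau|^2}m\Bigr).$$

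If $s\le4$, then $\cosh s/|\tau|^2\ge4/\pi^2$ and the bracket exceeds $1.3$. If $s\ge4$, both of these factors exceed $1$. In either case $\operatorname{Re}r(iy)>0.52(2m+1)>m+1$.

*The range $0<y\le y_0$.* Here we use the argument behind Julia's lemma. Put $\theta_l=|a_l-y_0|/|a_l+y_0|$. By Lemma 7.2,

$$\theta:=\prod_l\theta_l=\Bigl|\frac{F_m(-y_0)}{F_m(y_0)}\Bigr|<\frac15.$$

Apply Harnack's inequality to the positive harmonic function $a\mapsto\operatorname{Re}(iy+a)^{-1}$ on the right half-plane, with base point $y_0$. With (7.2), this gives

$$\operatorname{Re}r(iy)\ge\sum_l\frac{\operatorname{Re}a_l}{|iy+a_l|^2}\ge\frac{y_0}{y_0^2+y^2}\sum_l\frac{1-\theta_l}{1+\theta_l}\ge\frac1{2y_0}\cdot\frac{1-\theta}{1+\theta}\ge\frac1{3y_0}=m+1.$$

The third inequality uses the subadditivity of $\tanh$ on $[0,\infty]$. ∎

## References

- [BHS] J. Bastidas, C. Hohlweg, F. Saliola, *The Primitive Eulerian polynomial*, arXiv:2306.15556.
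- [BPV] M. de Borbon, D. Panov, A. P. Veselov, *Euclidean ∨-systems and real PK arrangements*, arXiv:2607.04859.
- [CH] M. Cuntz, I. Heckenberger, *Finite Weyl groupoids*, J. Reine Angew. Math. 702 (2015).
- [CM] M. Cuntz, P. Mücksch, *Supersolvable simplicial arrangements*, arXiv:1712.01605.
- [Cu] M. Cuntz, *Simplicial arrangements with up to 27 lines*, arXiv:1108.3000.
- [DHMPR] S. Degen, L. Henetmayr, M. Mišinová, P. Pielasa, F. Rieg, *On gamma-vectors and Chow polynomials of restrictions of reflection arrangements*, arXiv:2511.12408.
- [Ge] D. Geis, *On simplicial arrangements in $\mathbb P^3(\mathbb R)$ with splitting polynomial*, arXiv:1902.11185.
- [Gr] B. Grünbaum, *A catalogue of simplicial arrangements in the real projective plane*, Ars Math. Contemp. 2 (2009).
- [Me] E. Melchior, *Über Vielseite der projektiven Ebene*, Deutsche Math. 5 (1941).
- [MS] S. Manecke, R. Sanyal, *Inscribable fans II: Inscribed zonotopes, simplicial arrangements, and reflection groups*, arXiv:2203.11062.
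- [Si] T. S. R. Silva, *A sporadic simplicial arrangement of 51 lines*, arXiv:2610.28874.
- [YZ] A. L. B. Yang, P. B. Zhang, *The real-rootedness of Eulerian polynomials via the Hermite–Biehler theorem*, Proceedings of FPSAC 2015.
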